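\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools,mathrsfs}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\nobreak\smallskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\spec}{spec}
\allowdisplaybreaks

\title{On the Rydberg Formula and Seaton's Theorem for Atoms and Molecules}
\author{Claude}
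\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Rydberg formula from the many-electron Schr\"odinger equation for every neutral or positively charged atom or molecule with fixed nuclei. The highly excited levels form shells of exactly hydrogenic size, their quantum defects converge uniformly over the shell, and the limits are the eigenphases of the scattering matrix at the ionization threshold, as predicted by Seaton. No symmetry, smallness, or spectral condition at the threshold is assumed. The proof follows Fock's map through zero energy, where momentum space changes from a sphere into hyperbolic space. We also show that the hydrogen atom is determined among its bounded, compactly supported perturbations by the asymptotics of its eigenvalues.
\end{abstract}
\maketitle

\section{Introduction}
The Coulomb operator $-\frac12\Delta-\frac{z}{|x|}$ on $\R^3$ has the eigenvalues $-\frac{z^2}{2n^2}$, with multiplicity $n^2$. Rydberg \cite{R90} found that the excited levels of other atoms fall into series
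\begin{equation}\label{eq:rydberg}
E_n\approx\Sigma-\frac{z^2}{2(n-\delta)^2},
\end{equation}
where $\Sigma$ is the ionization threshold, $z$ is the charge of the ion left behind, and the \emph{quantum defect} $\delta$ depends on the series but not on $n$. Seaton \cite{S58,S83} identified $\pi\delta$ with the zero-energy limit of the non-Coulomb phase shift for the scattering of an electron by that ion. The usual derivations replace the atom by a radial differential equation, or by finitely many coupled ones.

This article proves both statements for the full Hamiltonian
\[
H_N\coloneqq\sum_{j=1}^N\Big(-\frac12\Delta_{x_j}-\sum_{l=1}^{N_0}\frac{Z_l}{|x_j-R_l|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\quad\text{on}\quad\HH^N\coloneqq\bigwedge\nolimits^{N}L^2(\R^3;\C^2).
\]
The charges $Z_l>0$ and positions $R_l\in\R^3$ are arbitrary, subject to
\[
z\coloneqq Z_1+\dots+Z_{N_0}-(N-1)>0.
\]
Let $\Sigma\coloneqq\inf\spec H_{N-1}$, and let $\KK\subset\HH^{N-1}$ be the finite-dimensional space of ground states of the ion (for $N=1$, $\Sigma=0$ and $\KK=\C$). The spectrum of $H_N$ below $\Sigma$ is discrete. We count eigenvalues with multiplicity, write each as $\Sigma-\frac{z^2}{2\nu^2}$, and call $\nu>0$ its \emph{effective quantum number}.

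Set $\hh\coloneqq\C^2\otimes\KK$ and $d\coloneqq\dim\hh$, and let $h\coloneqq-\frac12\Delta-\frac z{|x|}$ act on $L^2(\R^3;\hh)=L^2(\R^3;\C^2)\otimes\KK$. If $\mathcal A$ denotes the orthogonal projection onto antisymmetric functions, the wave operators
\begin{equation}\label{eq:wave}
\Omega_\pm\coloneqq\operatorname*{s-lim}_{t\to\pm\infty}e^{it(H_N-\Sigma)}\sqrt N\mathcal A\,e^{-ith}
\end{equation}
exist on the continuous subspace of $h$. In the expansion in Coulomb plane waves (see \S\ref{sec:h}), $\Omega_+^*\Omega_-$ acts at energy $E>0$ by an operator $S(E)$ on $L^2(\Sph^2;\hh)$. This is the electron-ion scattering matrix with its pure Coulomb factor removed. Our main result is the following.

\begin{theo}\label{th:main}
\textup{(i)} $S(E)$ is norm continuous for small $E>0$, and
\[
U\coloneqq\lim_{E\to0^+}S(E)
\]
exists in operator norm. The operator $U$ is unitary and $U-1$ is compact.

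\textup{(ii)} Fix $\mu_0\in(0,1)$ with $e^{2\pi i\mu_0}\notin\spec U$. List the eigenvalues of $U$ other than $1$ as $e^{2\pi i\delta_j}$, with $\delta_j\in(\mu_0-1,\mu_0)$ and $|\delta_1|\ge|\delta_2|\ge\cdots$. If there are only finitely many, put $\delta_j=0$ for the remaining $j$. For every large $n$, the operator $H_N$ has exactly $dn^2$ eigenvalues with $n-\mu_0\le\nu<n+1-\mu_0$. They can be labelled so that
\begin{equation}\label{eq:main}
E_{n,j}=\Sigma-\frac{z^2}{2(n-\delta_j)^2}+o(n^{-3})\quad\text{as }n\to\infty,\quad\text{uniformly in }1\le j\le dn^2.
\end{equation}
\end{theo}

\begin{rem}
We call these $dn^2$ eigenvalues the $n$th \emph{shell}. Consecutive hydrogenic levels are a distance of order $n^{-3}$ apart, and the shifts in \eqref{eq:main} are of the same order. They are therefore not given by first-order perturbation theory. The ion may be degenerate and may have a dipole moment, and $\Sigma$ may be an eigenvalue of $H_N$.
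\end{rem}

Let $\mathsf N(\nu)$ be the number of eigenvalues of $H_N$ below $\Sigma-\frac{z^2}{2\nu^2}$. The first corollary is an exact formula for this function.

\begin{cor}\label{cor:count}
If $\mu\in(0,1)$ and $e^{2\pi i\mu}\notin\spec U$, there is an integer $\Xi(\mu)$ such that
\[
\mathsf N(n-\mu)=\frac d6(n-1)n(2n-1)+\Xi(\mu)\quad\text{for all large }n.
\]
\end{cor}
To see this, take $\mu_0=\mu$ and add up the sizes of the shells. The second corollary is \eqref{eq:rydberg} in the form used for helium and the alkali metals.

\begin{cor}\label{cor:helium}
Suppose there is one nucleus, at the origin, and that $N=2$ or $\dim\KK=1$. Fix an orbital angular momentum $\ell$ and a total spin $\mathsf s$, where $\mathsf s\in\{0,1\}$ in the first case and $\mathsf s=\frac12$ in the second. Then $U$ acts on the corresponding part of $L^2(\Sph^2;\hh)$ as a scalar $e^{2\pi i\delta_{\ell,\mathsf s}}$, with $\delta_{\ell,\mathsf s}\in(\mu_0-1,\mu_0)$. For large $n$, the $n$th shell contains exactly one multiplet of type $(\ell,\mathsf s)$, and its energy is $\Sigma-\frac{z^2}{2(n-\delta_{\ell,\mathsf s})^2}+o(n^{-3})$.
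\end{cor}
Indeed, every operator in the proof of Theorem \ref{th:main} then commutes with $\operatorname{SO}(3)\times\operatorname{SU}(2)$, so the proof applies to each isotypic component. The representation $(\ell,\mathsf s)$ occurs once in $L^2(\Sph^2;\hh)$, and once in the $n$th eigenspace of $h$ if $n>\ell$.

\subsection{One-Body Potentials}
Let $V$ be real-valued with $|V(x)|\le C\jp x^{-2}$, where $\jp x\coloneqq(1+|x|^2)^{1/2}$. Take $\hh=\C$ and $\Sigma=0$, and let $S(E)$ be the scattering matrix of the pair $(h+V,h)$.

\begin{theo}\label{th:one}
Theorem \ref{th:main} holds for $h+V$, with $d=1$.
\end{theo}

We prove the two theorems together. In the appendix, we deduce that the hydrogen atom is spectrally rigid.

\begin{cor}\label{cor:rigid}
Let $V\in L^\infty(\R^3)$ be real-valued and compactly supported. If the effective quantum numbers $\nu_1\le\nu_2\le\cdots$ of $h+V$ satisfy $\operatorname{dist}(\nu_k,\mathbb Z)\to0$, then $V=0$.
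\end{cor}

\subsection{Prior Work}
For one electron in a radial potential that differs from the Coulomb potential by a short-range term, \eqref{eq:rydberg} and Ritz's corrections to it go back to Hartree \cite{H28}. The link with phase shifts and its extension to coupled channels are the subject of quantum defect theory; see \cite{S58,S83}, and \cite{KT05} for a short derivation in the radial case. The theory is applied to real atoms with great precision. For example, Drake and Bondy \cite{DB26} use it for helium up to $n=102$, and point out that Hartree's proof assumes a local, short-range, spherically symmetric correction.

For $H_N$ itself, Zhislin \cite{Z60} proved that there are infinitely many eigenvalues below $\Sigma$. Asymptotics of counting functions with remainder estimates were obtained by Vugalter and Zhislin \cite{VZ92} and Ivrii \cite{I98}. A remainder estimate does not detect $\delta$, since changing $\delta$ alters the counting function of a series by a bounded amount.

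More is known above the threshold. Low-energy limits of resolvents and scattering quantities for attractive Coulomb-like potentials were studied by Yafaev \cite{Y82}, Fournais and Skibsted \cite{FS04}, Derezi\'nski and Skibsted \cite{DS09}, and Sussman \cite{Su22}. Skibsted and Wang \cite{SW24} treat two-cluster thresholds of $N$-body operators by reduction to a one-body problem, including threshold eigenfunctions and elastic scattering. Theorem \ref{th:main}(i) and Steps 1--3 below are close to their work. The main new statement is (ii). We know of no earlier proof of it for a many-electron atom, or for a general nonradial $V$.

Fock \cite{F35} showed that the bound states of $h$ become spherical harmonics on $\Sph^3$ in momentum space, and Schwinger \cite{S64} used this to compute the resolvent. The version for positive energies, with hyperbolic space in place of the sphere, appears in \cite{BI66}. Lohr \cite{L24} made it a unitary map that intertwines the Coulomb and hyperbolic Poisson operators, and his paper is the starting point of ours. For the classical counterpart at all energies, due to Moser, Osipov, and Belbruno, see \cite{M83}.

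\subsection{Current Work}
We treat the spherical and hyperbolic Fock maps as a single family. For $z=1$ and energy $E$, momentum space has constant curvature $-2E$, and the singular part of the Coulomb resolvent is a Helmholtz resolvent of frequency one. In terms of the geodesic distance $s$, its kernel oscillates like
\[
e^{is}\quad\text{on hyperbolic space},\qquad \cos s-\cot(\pi\nu)\sin s\quad\text{on the sphere of radius }\nu.
\]
Both geometries flatten as $E\to0$, so the two resolvents have the same limit except that $i$ is replaced by $-\cot\pi\nu$. Lemma \ref{lem:key} proves this in operator norm, for all angular momenta at once and with weights that allow a dipole interaction. The periodicity of the cotangent gives Rydberg's formula, and the comparison with $i$ gives Seaton's theorem.

The other ingredients are versions of known methods: the Feshbach reduction, Agmon's bootstrap \cite{A75}, and the Birman--Schwinger principle. The description of eigenphases through a cotangent is familiar from abstract scattering theory \cite{P01}.

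\subsection{Future Work}
We do not obtain a rate in \eqref{eq:main}. In particular, we do not prove Ritz's refinement $\delta+\delta'n^{-2}+\cdots$ for many-electron atoms. Moving nuclei, and the series of resonances below excited states of the ion, are also left open.

\section{Background}
We rescale lengths by $z^{-1}$ and energies by $z^2$, so that from now on $h=-\frac12\Delta-\frac1r$ with $r\coloneqq|x|$. This divides the nuclear charges and the electron repulsion by $z$. Inner products are conjugate-linear in the first slot. We write
\[
H^k_m\coloneqq\{f:\jp x^mf\in H^k\},\qquad L^2_m\coloneqq H^0_m,\qquad Y\coloneqq H^{1/2}_{-1},\qquad Y^*=H^{-1/2}_1 .
\]
The inclusion $H^1\subset Y$ is compact. The factor $\hh$ is suppressed when it plays no role.

\subsection{Spectral and scattering theory of $h$}\label{sec:h}
The facts in this subsection are standard (see \cite{D64,HS00,Y10}). Put $G(\zeta)\coloneqq(h-\zeta)^{-1}$. For every $m$, the operator $G_1\coloneqq(h+1)^{-1}$ is an isomorphism $H^{-1}_m\to H^1_m$. By the limiting absorption principle, $G(\zeta):H^{-1}_1\to H^1_{-1}$ extends norm continuously from the upper half-plane to $(0,\infty)$.

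For $E=k^2/2$ and $\lambda=1/k$, the Poisson operator is
\[
P(E)\varphi(x)\coloneqq\frac1{2\pi\sqrt{1-e^{-2\pi\lambda}}}\int_{\Sph^2}e^{ik\theta\cdot x}\,{}_1F_1\big(i\lambda;1;ik(r-\theta\cdot x)\big)\varphi(\theta)\,d\theta .
\]
Up to normalization, this is the operator studied in \cite{L24}. The map $f\mapsto(P(E)^*f)_{E>0}$ diagonalizes $h$ on its continuous subspace, and
\begin{equation}\label{eq:stone}
G(E+i0)-G(E+i0)^*=2\pi i\,P(E)P(E)^*.
\end{equation}
The power series of ${}_1F_1$ shows that, as $E\to0^+$, the kernel of $P(E)$ converges locally uniformly to that of
\begin{equation}\label{eq:P}
P\varphi(x)\coloneqq\frac1{2\pi}\int_{\Sph^2}J_0\big(2\sqrt{r-\theta\cdot x}\big)\varphi(\theta)\,d\theta ,
\end{equation}
where $J_0$ is the Bessel function. If $\varphi\ne0$ is a spherical harmonic of degree $\ell$, the coefficient of $r^\ell$ in $P\varphi$ is a nonzero multiple of $\varphi$. Thus $P\varphi$ is the regular solution of $hu=0$ with angular part $\varphi$.

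\subsection{Spectral and scattering theory of $H_N$}\label{sec:HN}
By the HVZ theorem and Zhislin's theorem, the essential spectrum of $H_N$ is $[\Sigma,\infty)$, and $\Sigma$ is an isolated eigenvalue of $H_{N-1}$ of finite multiplicity. Elements of $\KK$ decay exponentially in $H^2$ (see \cite{HS00}). If $\iota:\KK\to\HH^{N-1}$ is the inclusion, there is $c>0$ with
\begin{equation}\label{eq:gap}
H_{N-1}-\Sigma\ge c(1-\iota\iota^*).
\end{equation}
The limits \eqref{eq:wave} exist by Dollard's theorem \cite{D64} and the chain rule.

We use the stationary formula of two-space scattering theory \cite[\S2.8, \S5.5]{Y92} in the following form. Let $H$ be self-adjoint on a Hilbert space $\HH$. Let $J:L^2(\R^3;\hh)\to\HH$ be an isometry that maps $H^2$ into the domain of $H$, and suppose that $T\coloneqq HJ-Jh$ is bounded from $H^1_{-2}$ to $\HH$. If
\[
\mathsf t(\zeta)\coloneqq J^*T-T^*(H-\zeta)^{-1}T:Y\to Y^*
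\]
extends norm continuously from the upper half-plane to an interval in $(0,\infty)$, then on that interval the scattering matrix of $(H,h,J)$ is
\begin{equation}\label{eq:stat}
S(E)=1-2\pi i\,P(E)^*\mathsf t(E+i0)P(E).
\end{equation}

\subsection{The Fock map on both sides of the threshold}
For $E\in\R$, give $X_E\coloneqq\{\xi\in\R^3:|\xi|^2>2E\}$ the metric $4(|\xi|^2-2E)^{-2}|d\xi|^2$, of curvature $-2E$. Up to one missing point, $X_E$ is a sphere, Euclidean space, or hyperbolic space, according to the sign of $E$. Define
\[
D_E\coloneqq\big(|\xi|^2|\eta|^2-4E\,\xi\cdot\eta+4E^2\big)^{1/2}=|\xi|\Big|\eta-\frac{2E\xi}{|\xi|^2}\Big|,\qquad
\sigma\coloneqq\frac{-2E|\xi-\eta|^2}{(|\xi|^2-2E)(|\eta|^2-2E)} .
\]
With $p\coloneqq\sqrt{2|E|}$, the geodesic distance is
\begin{equation}\label{eq:dist}
s_E(\xi,\eta)=\frac2p\arctan\frac{p|\xi-\eta|}{D_E},\qquad\frac{2|\xi-\eta|}{D_0},\qquad\frac2p\operatorname{artanh}\frac{p|\xi-\eta|}{D_E}
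\end{equation}
for $E<0$, $E=0$, and $E>0$, respectively. Where $\xi,\eta\in X_E$, $\xi\ne\eta$, and $D_E\ne0$, it is smooth jointly in $(E,\xi,\eta)$. Its mixed Hessian $\partial_\xi\partial_\eta s_E$ has rank two there, as for any distance function in dimension three away from the diagonal and the cut locus.

The next lemma is a rearrangement of Schwinger's formula \cite{S64}. For $E>0$ we abbreviate $G(E+i0)$ to $G(E)$. Kernels are tested against functions in $C_c^\infty(\{|\xi|^2\ne2E\})$.

\begin{lem}\label{lem:fock}
Put $\gamma\coloneqq-\cot\pi\nu$ if $E=-\frac1{2\nu^2}$ with $\nu>0$, $\nu\notin\mathbb Z$, and put $\gamma\coloneqq i$ if $E>0$. In momentum space, $r^{-1}G(E)r^{-1}$ has the kernel
\begin{equation}\label{eq:kernel}
1_{X_E}(\xi)1_{X_E}(\eta)\,\frac{\cos s_E+\gamma\sin s_E}{\pi|\xi-\eta|D_E}+\frac{\Phi_E(\xi,\eta)}{2\pi^2|\xi-\eta|^2}.
\end{equation}
Here $|\Phi_E|$ is bounded by an absolute constant. As $E\to0$ from either side, $\Phi_E$ converges almost everywhere to $-\int_0^\infty e^{-\tau}s_0^2(\tau^2+s_0^2)^{-1}d\tau$.
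\end{lem}

\begin{proof}
Let $E<0$, so that $p=1/\nu$. Put $\Theta\coloneqq\frac12(|\xi|^2+p^2)$ and $K\coloneqq\Theta^{-1/2}r^{-1}\Theta^{-1/2}$. Then $h-E=\Theta^{1/2}(1-K)\Theta^{1/2}$, and hence
\[
r^{-1}=\Theta^{1/2}K\Theta^{1/2},\qquad r^{-1}G(E)r^{-1}=\Theta^{1/2}K^2(1-K)^{-1}\Theta^{1/2}.
\]
The stereographic projection $\omega=(2p\xi,|\xi|^2-p^2)/(|\xi|^2+p^2)$ has conformal factor $p/\Theta$. Fock's unitary map onto $L^2(\Sph^3)$ is $f\mapsto(\Theta/p)^{3/2}\widehat f$. As $r^{-1}$ has the kernel $(2\pi^2|\xi-\eta|^2)^{-1}$, this map takes $K$ to the operator with kernel $\nu(2\pi^2|\omega-\omega'|^2)^{-1}$. That operator equals $\nu/n$ on spherical harmonics of degree $n-1$. The projection onto these harmonics has the kernel $n\sin(n\vartheta)/(2\pi^2\sin\vartheta)$, where $\vartheta=ps_E$ is the angle between $\omega$ and $\omega'$, and $\sin^2(\vartheta/2)=\sigma$. Therefore $r^{-1}G(E)r^{-1}$ has the kernel $\mathcal I/(2\pi^2|\xi-\eta|^2)$, where
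\begin{equation}\label{eq:schwinger}
\mathcal I=2\nu\tan\frac\vartheta2\sum_{n\ge1}\frac{\sin n\vartheta}{n-\nu},\qquad\text{and}\qquad
\mathcal I=\int_0^\infty\frac{2\nu\sigma e^{\nu t}\,dt}{\cosh t-1+2\sigma}\quad\text{if }\nu<1.
\end{equation}
The second form follows from $\sum e^{-nt}\sin n\vartheta=\frac12\sin\vartheta/(\cosh t-\cos\vartheta)$. In the first form, insert
\[
\frac1{n-\nu}=\frac{2n}{n^2-\nu^2}-\frac1{n+\nu},\qquad\sum_{n\ge1}\frac{2n\sin n\vartheta}{n^2-\nu^2}=\pi(\cos\nu\vartheta-\cot\pi\nu\,\sin\nu\vartheta).
\]
Since $\nu\tan(\vartheta/2)=|\xi-\eta|/D_E$, this gives \eqref{eq:kernel} with
\[
\Phi_E=-\int_0^\infty\frac{2\sigma e^{-\tau}\,d\tau}{\cosh(\tau/\nu)-1+2\sigma}\in[-1,0].
\]
As $E\to0^-$ we have $4\nu^2\sigma\to s_0^2$, and the stated limit follows by dominated convergence.

To reach positive energies, note that
\[
\sigma=\frac{|\xi-\eta|^2}{(\nu^{-1}+\nu|\xi|^2)(\nu^{-1}+\nu|\eta|^2)}
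\]
is never negative when $\Re\nu>0$. So the integral formula in \eqref{eq:schwinger} continues analytically to $0<\Re\nu<1$. The limit $E+i0$ with $E>0$ corresponds to $\nu\to i\lambda$, $\lambda=1/p$. Before taking it, deform the contour to $[0,\frac{i\pi}2]\cup(\frac{i\pi}2+[0,\infty))$. A pole is crossed exactly when $1-2\sigma$ lies in the open first quadrant.

If $\xi$ and $\eta$ are on opposite sides of the sphere $|\xi|=p$, then $\sigma\ge1$ in the limit, and no pole is crossed. If they are on the same side, then $\sigma<0$ in the limit, and
\[
\frac12\partial_E\log(-\sigma)=\frac1{p^2}+\frac1{|\xi|^2-p^2}+\frac1{|\eta|^2-p^2}
\]
is negative inside the sphere and positive outside. So a pole is crossed exactly when $\xi,\eta\in X_E$. In that case $\sigma=-\sinh^2(ps_E/2)$, the pole tends to $t=ps_E$, and it contributes
\[
2\pi\lambda\tanh(ps_E/2)\,e^{is_E}=2\pi|\xi-\eta|D_E^{-1}e^{is_E}.
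\]
The residue and the deformed integral stay bounded on the supports of the test functions, so we may pass to the limit. We obtain \eqref{eq:kernel} with
\[
\Phi_E=-\int_0^{\pi\lambda/2}\frac{2\sigma e^{-\tau}\,d\tau}{\cos(\tau/\lambda)-1+2\sigma}
+e^{-\pi\lambda/2}\int_0^\infty i\lambda e^{i\lambda t}q(t)\,dt,\qquad q(t)\coloneqq\frac{2\sigma}{i\sinh t-1+2\sigma}.
\]
Because $\sigma\notin(0,1)$, the first integrand is bounded by $2e^{-\tau}$, and $|q(0)|\le2$. The total variation of $q$ is $\frac\pi2|q(0)|$, so an integration by parts bounds the second term by $(2+\pi)e^{-\pi\lambda/2}$. Finally, $-4\lambda^2\sigma\to s_0^2$ as $E\to0^+$, which gives the same limit as before.
\end{proof}

\section{Proof of Theorem \ref{th:main}}
There are four steps. The first reduces $H_N$ near $\Sigma$ to a perturbation of $h$, and the second removes a possible eigenvalue at $\Sigma$. The third computes $U$, and the fourth counts eigenvalues. They rest on the following lemma.

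\begin{lem}\label{lem:key}
There is a bounded symmetric operator $G_*:H^{-1}_1\to H^1_{-1}$ such that, in the norm of operators between these spaces,
\begin{align}
\lim_{E\to0^+}G(E+i0)&=G_+\coloneqq G_*+i\pi PP^*,\label{eq:above}\\
\lim_{n\to\infty}G\Big(-\frac1{2(n-\mu)^2}\Big)&=G_\mu\coloneqq G_*+\pi\cot(\pi\mu)PP^*,\qquad0<\mu<1.\label{eq:below}
\end{align}
The operators $G_*$ and $PP^*$ are compact from $Y^*$ to $Y$, and $P(E)\to P$ in norm as operators $L^2(\Sph^2)\to Y$. Moreover, $hG_+=1$, and
\begin{equation}\label{eq:left}
G_*hf=f,\qquad P^*hf=0\qquad\text{for }f\in H^1_1 .
\end{equation}
\end{lem}

\begin{proof}
The operator $\mathcal Z\coloneqq\jp{-i\nabla}\,r\,G_1$ is bounded from $H^{-1}_1$ to $L^2$. By the resolvent identity,
\[
G(E)=G_1+(E+1)G_1^2+(E+1)^2\mathcal Z^*\big[\jp{-i\nabla}^{-1}r^{-1}G(E)r^{-1}\jp{-i\nabla}^{-1}\big]\mathcal Z .
\]
We therefore study the kernel \eqref{eq:kernel}, multiplied by $\jp\xi^{-1}\jp\eta^{-1}$, as an operator on $L^2$.

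The term with $\Phi_E$ is dominated by a multiple of $\jp\xi^{-1}|\xi-\eta|^{-2}\jp\eta^{-1}$, which is the kernel of a compact operator. So the parts where $|\xi|>1/\varepsilon$ or $|\eta|>1/\varepsilon$ have small norm, uniformly in $E$. By Schur's test, so does the part where $|\xi-\eta|<\varepsilon$. The rest converges in Hilbert--Schmidt norm. Hence this term has a two-sided norm limit as $E\to0$.

We claim the same for $\jp\xi^{-1}A\jp\eta^{-1}$, where $A$ has either of the two kernels
\[
1_{X_E}(\xi)1_{X_E}(\eta)\,m_E(\xi,\eta)\,e^{\pm is_E(\xi,\eta)},\qquad m_E\coloneqq\frac1{|\xi-\eta|D_E}.
\]
Put $\rho_j\coloneqq2^jp$, $B_0\coloneqq\{|\xi|\le2p\}$, and $B_j\coloneqq\{\rho_j<|\xi|\le2\rho_j\}$ for $j\ge1$. Let $A_{ij}\coloneqq1_{B_i}A1_{B_j}$. If $i\ge j+2$, then $m_E\le C\rho_i^{-2}|\eta-2E\xi/|\xi|^2|^{-1}$ on $B_i\times B_j$, so the square of the Hilbert--Schmidt norm of $A_{ij}$ is at most $C\rho_j/\rho_i$. By symmetry,
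\begin{equation}\label{eq:blocks}
\|A_{ij}\|\le C2^{-|i-j|/2}
\end{equation}
for $|i-j|\ge2$.

Now fix $M$, let $|i-j|\le M$, and rescale both variables by $\rho=\rho_i$. This replaces $E$ by $E'=E/\rho^2\in[-\frac12,\frac12]$ and the phase by $\pm s_{E'}/\rho$. On the rescaled block, $|\xi|+|E'|^{1/2}$ and $|\eta|+|E'|^{1/2}$ lie between positive constants that depend only on $M$. If $|\xi|$ is small, it follows that $D_{E'}\ge2|E'|-|\xi||\eta|$ is bounded below. Otherwise, $m_{E'}\le C|\xi-\eta|^{-1}|\eta-2E'\xi/|\xi|^2|^{-1}$. In both cases
\begin{equation}\label{eq:54}
\sup_\xi\int m_{E'}^{5/4}\,d\eta\le C_M
\end{equation}
on the block, and likewise with $\xi$ and $\eta$ exchanged. Schur's test now gives \eqref{eq:blocks} for all $i,j$.

Next we use the oscillation to show that
\begin{equation}\label{eq:osc}
\|A_{ij}\|\to0\quad\text{as }\rho_i\to0,\quad\text{uniformly in }E,i,j\text{ with }|i-j|\le M.
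\end{equation}
It suffices to consider a sequence along which the rescaled block is fixed and $E'\to E''$. The set
\[
\{\xi=\eta\}\cup\{D_{E''}=0\}\cup\{|\xi|^2=2E''\}\cup\{|\eta|^2=2E''\}
\]
is closed and has measure zero. Use a smooth cutoff to split off the part of the kernel in a neighborhood $\mathcal U$ of this set in the block. For $L>0$, that part is bounded by $m_{E'}1_{\{m_{E'}>L\}}+L1_{\mathcal U}$. By \eqref{eq:54}, its norm is at most $C_ML^{-1/4}+L|\mathcal U|^{1/2}$, which can be made arbitrarily small.

On the support of the remaining part, the amplitude and $s_{E'}$ converge in $C^\infty$. After a finite partition of unity, some $\partial_{\xi_k}\partial_{\eta_l}s_{E'}$ is bounded away from zero on each piece. We apply H\"ormander's estimate for nondegenerate oscillatory integral operators \cite{H73} in $(\xi_k,\eta_l)$, with the other variables frozen. It bounds the norm by $C\rho^{1/2}$, which proves \eqref{eq:osc}.

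Summing along the diagonals $i-j=\text{const}$, we see from \eqref{eq:blocks} and \eqref{eq:osc} that $A$ is uniformly bounded and that
\[
\sup_{0<p\le\varepsilon}\big(\|1_{\{|\xi|<\varepsilon\}}A\|+\|A1_{\{|\eta|<\varepsilon\}}\|\big)\to0\quad\text{as }\varepsilon\to0 .
\]
The weights make the parts where $|\xi|>1/\varepsilon$ or $|\eta|>1/\varepsilon$ small as well. On $\varepsilon\le|\xi|,|\eta|\le1/\varepsilon$ and for small $p$, the kernel is $O(|\xi-\eta|^{-1})$. It converges pointwise there by \eqref{eq:dist}, hence in Hilbert--Schmidt norm. This proves the claim.

We have shown that $G(E)=G'(E)+\gamma G''(E)$, where $G''(E)$ comes from the sine term, and that $G'(E)$ and $G''(E)$ have two-sided norm limits $G_*$ and $G''$. These are symmetric, since the limiting kernels are real and symmetric. For $E<0$, $G(E)$ maps $Y^*$ into $H^1$, so it is compact from $Y^*$ to $Y$. Thus $G_*+\cot(\pi\mu)G''$ is compact for every $\mu$, and so are $G_*$ and $G''$.

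By \eqref{eq:stone}, $\pi P(E)P(E)^*\to G''$ in norm. In particular, $P(E)^*$ is uniformly bounded on $Y^*$. It converges to $P^*$ on $C_c^\infty$ by \eqref{eq:P}, hence strongly, so $G''=\pi PP^*$. Given $\varepsilon>0$, there is a closed subspace of finite codimension in $Y^*$ on which $P^*$ has norm less than $\varepsilon$. The same is then true of $P(E)^*$ for small $E$. Hence $P(E)^*\to P^*$ in norm.

Finally, let $E\to0$ in $hG(E)=1+EG(E)$ and in $G(E)hf=f+EG(E)f$. The first identity gives $hG_+=1$. The second gives $G_\mu hf=f$ for all $\mu$, which is \eqref{eq:left}.
\end{proof}

In Step 2 we also need the following estimate, which is proved in the appendix.

\begin{lem}\label{lem:div}
If $\alpha\ge1$, $F\in L^2_\alpha$, and $P^*F=0$, then
\[
\|r^{\alpha-3/2}G_*F\|\le C_\alpha\|r^\alpha F\|.
\]
For $\alpha>1$, one can take $C_\alpha=(2\alpha-2)^{-1/2}$.
\end{lem}

\step{1}{Reduction to one electron.}
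We first replace $\sqrt N\mathcal A$ by an exact isometry. Write $x'=(x_2,\dots,x_N)$. Let $\beta_x$ be multiplication by $\beta(|x'|/|x|)$, where $\beta\in C_c^\infty([0,\frac12))$ is real and equals $1$ near $0$. For $|x|\ge R$, with $R>2\max|R_l|$ large, define the isometry
\[
\jmath(x)\coloneqq\beta_x\iota\,(\iota^*\beta_x^2\iota)^{-1/2}:\KK\to\HH^{N-1}.
\]
The difference $\jmath(x)-\iota$ and its $x$-derivatives decay rapidly in $x$, as maps into any polynomially weighted $H^2$ space.

Choose smooth, real, radial functions $a,b$ with $a^2+b^2=1$, where $a=0$ near $\{|x|\le R\}$ and $b$ has compact support. Define
\begin{gather*}
\HH\coloneqq\HH^N\oplus L^2(\R^3;\hh),\qquad H_0\coloneqq(H_N-\Sigma)\oplus(h+1),\qquad w\coloneqq\max_j\jp{x_j}\oplus\jp x,\\
Jf\coloneqq\big(\sqrt N\mathcal A[a(x_1)\jmath(x_1)f(x_1)],\ bf\big).
\end{gather*}
Let $\QQ$ be the form domain of $H_0$, which consists of $H^1$ functions, and put $\QQ_m\coloneqq w^{-m}\QQ$ and $\QQ_\infty\coloneqq\bigcap_m\QQ_m$.

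The function $a\jmath f$ is supported where $|x'|\le|x_1|/2$, so the $N$ terms of its antisymmetrization have disjoint supports. Consequently, $J$ is an isometry and $\phi(w)J=J\phi(\jp x)$ for any function $\phi$. Both $J$ and $J^*$ preserve $H^1$. Since $h+1\ge\frac12$, the negative eigenvalues of $H_0$ are those of $H_N-\Sigma$. Since $\|Jf-(\sqrt N\mathcal Af,0)\|\le C\|f\|_{L^2_{-1}}$, the triple $(H_0,h,J)$ has the scattering matrix $S(E)$.

We have $H_N-\Sigma=h_{x_1}+(H_{N-1}-\Sigma)+I$, where $I$ is a sum of Coulomb potentials in $x_1$ of total charge zero. Hence $|I|\le C\jp{x'}|x_1|^{-2}$ on the support of $a\jmath f$. The second component of $(H_0J-Jh)f$ is $bf+[h,b]f$. The first is $\sqrt N\mathcal A$ applied to
\[
aI\jmath f+a(H_{N-1}-\Sigma)\jmath f-\tfrac12\Delta(a\jmath)f-\nabla(a\jmath)\cdot\nabla f .
\]
The coefficient of $f$ in the first term has norm $O(\jp{x_1}^{-2})$. The other coefficients are smooth in $x_1$ and decay rapidly with their derivatives.

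For use in Step 2, let $\Pi$ be the orthogonal projection onto any finite-dimensional subspace of $\QQ_\infty$, possibly $\{0\}$. Put $H\coloneqq H_0+\Pi$ and $T\coloneqq HJ-Jh$. The computation above, with an integration by parts for $T^*$, shows that
\begin{equation}\label{eq:T}
T:H^1_m\to w^{-m-2}\HH\quad\text{and}\quad T^*:\QQ_m\to L^2_{m+2}\quad\text{are bounded for all }m\in\R .
\end{equation}
In particular, $J^*T=J^*HJ-h$ is symmetric and maps $H^1_{-1}$ to $L^2_1$. By duality and interpolation, it maps $Y$ to $Y^*$.

We claim that there are $c,C>0$ with
\begin{equation}\label{eq:coer}
\langle g,H_0g\rangle\ge c\|g\|_{\QQ}^2-C\|1_{\{w\le C\}}g\|^2\qquad\text{for }g\in\QQ\cap\ker J^*.
\end{equation}
Write $g=(u,v)$. For large $L$, take a partition of unity $\sum_{j=0}^N\chi_j^2=1$ on $\R^{3N}$ with $|\nabla\chi_j|\le C/L$ and $\chi_0$ compactly supported. For $j\ge1$, we require $\chi_j$ to be supported in $\{|x_j|\ge L\}$ and symmetric in the other variables. Dropping the kinetic energy and the repulsion of the first electron, we get from \eqref{eq:gap}
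\[
\langle\chi_1u,(H_N-\Sigma)\chi_1u\rangle\ge(c-C/L)\|\chi_1u\|^2-c\|\iota^*\chi_1u\|^2 .
\]
For $|x_1|\ge L$, the condition $J^*g=0$ says that $\jmath(x_1)^*u(x_1,\cdot)=0$. Also, $|\chi_1(x_1,x')-\chi_1(x_1,0)|\le C|x'|/L$. These two facts give $\|\iota^*\chi_1u\|\le C\|u\|/L$. The same argument applies to each $\chi_j$ with $j\ge1$. For large $L$, the IMS formula and $h+1\ge\frac12$ now yield \eqref{eq:coer} with $\|g\|$ in place of $\|g\|_\QQ$. Adding a small multiple of the inequality $\langle g,H_0g\rangle\ge c\|g\|_\QQ^2-C\|g\|^2$ proves the claim.

Let $H^\perp$ be the self-adjoint operator on $\ker J^*$ defined by the form of $H$. By \eqref{eq:coer} and Rellich's theorem, its essential spectrum has a positive lower bound. Hence $1-JJ^*=Q_1+Q_2$, where $Q_2\coloneqq1_{(-\infty,0]}(H^\perp)$ has finite rank and $H^\perp$ has a positive lower bound on the range of $Q_1$. Put $\bY\coloneqq Y\oplus\operatorname{Ran}Q_2$ and $\bG(\zeta)\coloneqq G(\zeta)\oplus1$. For $\zeta$ near $0$, eliminating $\operatorname{Ran}Q_1$ from $H-\zeta$ leaves the Schur complement
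\[
\mathbf M(\zeta)\coloneqq\big((h-\zeta)\oplus1\big)+\bV(\zeta),\qquad
\bV(\zeta)\coloneqq\begin{pmatrix}J^*T-T^*(H^\perp-\zeta)^{-1}Q_1T&T^*Q_2\\Q_2T&H^\perp-\zeta-1\end{pmatrix}.
\]
By \eqref{eq:T}, $\bV(\zeta):\bY\to\bY^*$ is bounded, analytic near $0$, and symmetric for real $\zeta$. If $n_-$ denotes the negative index of a Hermitian form, then
\begin{equation}\label{eq:index}
n_-(H-E)=n_-(\mathbf M(E))\qquad\text{for small }E<0.
\end{equation}

For nonreal $\zeta$ near $0$, the operator $J^*(H-\zeta)^{-1}J$ is the upper left entry of
\[
\mathbf M^{-1}=\bG-\bG\bV(1+\bG\bV)^{-1}\bG .
\]
Here $1+\bG\bV$ is invertible because it is injective and $\bG$ is compact. By the resolvent identity, $J^*(H-\zeta)^{-1}J$ also equals $G-G\mathsf tG$. Therefore
\begin{equation}\label{eq:t}
\mathsf t(\zeta)\text{ is the upper left entry of }\bV(\zeta)\big(1+\bG(\zeta)\bV(\zeta)\big)^{-1}.
\end{equation}
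From now on, $\bV\coloneqq\bV(0)$, $\bG_+\coloneqq G_+\oplus1$, and $\bG_\mu\coloneqq G_\mu\oplus1$. We regard $P$ as a map into $\bY$.

For Theorem \ref{th:one}, take instead $H_0=h+V$, $J=1$, and $w=\jp x$. Then \eqref{eq:T} is clear and $\ker J^*=\{0\}$. The remaining steps apply to both theorems.

\step{2}{$\Pi$ can be chosen so that $1+\bG_+\bV$ is invertible, without changing $S(E)$ or the negative eigenvalues.}
For the moment, let $\Pi$ be arbitrary, and suppose that $\psi=(f,g_2)\in\bY$ satisfies $\psi=-\bG_+\bV\psi$. As $\langle\bV\psi,\psi\rangle$ is real, \eqref{eq:above} gives $P^*\bV\psi=0$. Put
\[
g\coloneqq g_2-(H^\perp)^{-1}Q_1Tf\in\QQ\cap\ker J^*,\qquad F\coloneqq-J^*Tf-T^*g.
\]
Then $P^*F=0$, $f=G_*F\in H^1_{-1}$, and
\begin{equation}\label{eq:system}
hf=F,\qquad H^\perp g=-(1-JJ^*)Tf .
\end{equation}

Suppose that $f\in H^1_m$ for some $m\ge-1$. Let $\phi\coloneqq\min(w+L,M)^{m+2}$, so that $|\nabla\phi|\le C_m\phi/L$. Since $\phi$ commutes with $JJ^*$, we may test the second equation against $\phi^2g$. This gives
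\[
\langle\phi g,H_0\phi g\rangle\le\tfrac12\big\||\nabla\phi|g\big\|^2+\|\phi g\|\,\|\phi Tf\|+\|g\|\,\|\phi^2\Pi g\| .
\]
Fix $L$ large. By \eqref{eq:coer} and \eqref{eq:T}, $\|\phi g\|_\QQ$ stays bounded as $M\to\infty$, so $g\in\QQ_{m+2}$. It follows that $F\in L^2_{m+2}$. Lemma \ref{lem:div} gives $f\in L^2_{m+1/2}$, and then $f=G_1(F+f)\in H^1_{m+1/2}$. By induction, $\Psi\coloneqq Jf+g\in\QQ_\infty$, and \eqref{eq:system} says that $H\Psi=0$.

Conversely, let $\Psi\in\QQ_\infty\cap\ker H$. Then $f=J^*\Psi$ and $g=\Psi-Jf$ satisfy \eqref{eq:system}, and $f=G_+F$ by \eqref{eq:left}. Hence $\Psi\mapsto(J^*\Psi,Q_2\Psi)$ is an isomorphism
\[
\QQ_\infty\cap\ker H\cong\ker(1+\bG_+\bV).
\]
The right side is finite-dimensional, because $\bG_+\bV$ is compact. Applying this with $\Pi=0$ shows that $\mathscr N\coloneqq\QQ_\infty\cap\ker H_0$ is finite-dimensional.

We now take $\Pi$ to be the projection onto $\mathscr N$. If $\Psi\in\QQ_\infty$ and $(H_0+\Pi)\Psi=0$, then pairing with $\mathscr N$ gives $\Pi\Psi=0$. So $H_0\Psi=0$, whence $\Psi\in\mathscr N$ and $\Psi=0$. By the Fredholm alternative, $1+\bG_+\bV$ is invertible. Adding $\Pi$ only moves finitely many eigenvectors from energy $0$ to energy $1$, so it affects neither the negative eigenvalues nor the wave operators.

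\step{3}{The limit $U$ and its eigenvalues.}
By Step 2 and \eqref{eq:above}, $1+\bG(E+i0)\bV(E)$ is invertible for small $E>0$. By \eqref{eq:t}, $\mathsf t$ has norm continuous boundary values there, so \eqref{eq:stat} applies. Lemma \ref{lem:key} then gives, in norm,
\begin{equation}\label{eq:U}
\lim_{E\to0^+}S(E)=U=1-2\pi i\,\tau,\qquad\tau\coloneqq P^*\bV(1+\bG_+\bV)^{-1}P .
\end{equation}
The operator $\tau$ is compact. From $\bG_+-\bG_+^*=2\pi iPP^*$ we get $\tau-\tau^*=-2\pi i\,\tau^*\tau$, so $U^*U=1$. Since $U-1$ is compact, $U$ is unitary. This proves (i).

For $0<\mu<1$, the equation $(1+\bG_\mu\bV)\psi=0$ is equivalent to
\[
\psi=-\pi(\cot\pi\mu-i)(1+\bG_+\bV)^{-1}P\varphi,\qquad\varphi=P^*\bV\psi .
\]
Eliminating $\psi$ leaves $\varphi=-\pi(\cot\pi\mu-i)\tau\varphi$, that is, $U\varphi=e^{2\pi i\mu}\varphi$. Therefore
\begin{equation}\label{eq:iso}
P^*\bV:\ker(1+\bG_\mu\bV)\to\ker(U-e^{2\pi i\mu})\quad\text{is an isomorphism.}
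\end{equation}
Call $\mu$ \emph{regular} if these kernels are trivial. The other values form a discrete subset of $(0,1)$.

\step{4}{Counting the eigenvalues.}
Identify $\bY^*$ with $\bY$ by the Riesz map, so that $\bV(E)$ is self-adjoint and $\bG(E)$ is self-adjoint and compact for small $E=-\frac1{2\nu^2}$ with $\nu\notin\mathbb Z$. Let $\Lambda$ be the inclusion of $\mathscr D\coloneqq H^1\oplus\operatorname{Ran}Q_2$ in $\bY$. Suppose that $\mathbf A:\mathscr D\to\mathscr D^*$ is symmetric and invertible, and that $\mathbf B$ is positive and invertible on $\bY$. Completing the square in $\left(\begin{smallmatrix}\mathbf A&\Lambda^*\\\Lambda&\mathbf B^{-1}\end{smallmatrix}\right)$ in the two possible ways gives
\begin{equation}\label{eq:BS}
n_-(\mathbf A-\Lambda^*\mathbf B\Lambda)=n_-(\mathbf A)+n_-(\mathbf B^{-1}-\Lambda\mathbf A^{-1}\Lambda^*).
\end{equation}

Let $c>\|\bV(E)\|$ be such that $1+c\bG(E)$ is invertible, and take $\mathbf A=((h-E)\oplus1)+c\Lambda^*\Lambda$. Then $\mathbf A$ is invertible, $n_-(\mathbf A)$ is finite, and $\Lambda\mathbf A^{-1}\Lambda^*=\bG(E)(1+c\bG(E))^{-1}$. Apply \eqref{eq:BS} with $\mathbf B=c-\bV(E)$ and with $\mathbf B=c$, and subtract. By \eqref{eq:index},
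\begin{equation}\label{eq:diff}
\mathsf N(\nu)-d\sum_{1\le k<\nu}k^2=n_-\big(\mathcal L(\bV(E),\bG(E))\big)-n_-\big(1+c\bG(E)\big),
\end{equation}
where
\begin{align*}
\mathcal L(W,\mathcal G)&\coloneqq(c-W)^{-1}-\mathcal G(1+c\mathcal G)^{-1}\\
&=(1+c\mathcal G)^{-1}(1+\mathcal GW)(c-W)^{-1}.
\end{align*}
Both operators on the right of \eqref{eq:diff} are compact perturbations of positive invertible operators. Their negative indices are thus finite, and locally constant wherever the operators are invertible.

Fix any $\mu_1\in(0,1)$, and choose $c>\|\bV\|$ so that $1+c\bG_\mu$ is invertible for $\mu$ near $\mu_1$. If such a $\mu$ is regular, then $\mathcal L(\bV,\bG_\mu)$ is invertible too. By \eqref{eq:below}, for $\nu=n-\mu$ and large $n$, the right side of \eqref{eq:diff} equals
\[
\Xi(\mu)\coloneqq n_-\big(\mathcal L(\bV,\bG_\mu)\big)-n_-(1+c\bG_\mu).
\]
In particular, $\Xi$ does not depend on $c$, and it is locally constant on the regular set.

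To find its jump at $\mu_1$, use the parameter $y=\pi\cot\pi\mu$, which decreases with $\mu$. We have
\[
\partial_y\mathcal L(\bV,\bG_\mu)=-(1+c\bG_\mu)^{-1}PP^*(1+c\bG_\mu)^{-1}.
\]
The kernel of $\mathcal L(\bV,\bG_{\mu_1})$ consists of the vectors $v=(c-\bV)\psi$ with $\psi\in\ker(1+\bG_{\mu_1}\bV)$. For these, $(1+c\bG_{\mu_1})^{-1}v=-\bV\psi$. Hence $\langle v,\partial_y\mathcal L\,v\rangle=-\|P^*\bV\psi\|^2$, which is negative for $v\ne0$ by \eqref{eq:iso}. All the zero eigenvalues therefore cross in the same direction, and
\[
\Xi(\mu_1-0)-\Xi(\mu_1+0)=\dim\ker(U-e^{2\pi i\mu_1}).
\]

It follows that, for regular $\mu'<\mu''$ and all large $n$,
\begin{align}
\mathsf N(n+1-\mu_0)-\mathsf N(n-\mu_0)&=dn^2,\label{eq:shell}\\
\mathsf N(n-\mu')-\mathsf N(n-\mu'')&=\sum_{\mu'<\mu<\mu''}\dim\ker(U-e^{2\pi i\mu}).\label{eq:window}
\end{align}
The first identity is the size of the shell. Let $\varepsilon>0$ be small and different from every $|\delta_j|$. Apply \eqref{eq:window} to intervals in $[\varepsilon,\mu_0]$, and, with $n+1$ in place of $n$, to intervals in $[\mu_0,1-\varepsilon]$. This shows that, for large $n$, the levels in the $n$th shell with $|n-\nu|>\varepsilon$ can be matched bijectively with the finitely many $j$ for which $|\delta_j|>\varepsilon$, in such a way that $n-\nu\to\delta_j$. Any labelling of the other levels has $|n-\nu-\delta_j|\le2\varepsilon$. Letting $\varepsilon\to0$ slowly with $n$ gives \eqref{eq:main}. This completes the proof of Theorems \ref{th:main} and \ref{th:one}. \qed

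\section{Appendix: Solutions without Radiation and Spectral Rigidity}

\begin{proof}[Proof of Lemma \ref{lem:div}]
First let $F=hf$, where $f\in H^2$ has compact support. Then $G_*F=f$ by \eqref{eq:left}. Put $r=e^t$ and $v\coloneqq r^{\alpha-1/2}f$. By Hardy's inequality, $v\in H^2(\R\times\Sph^2)$. A computation gives $2r^{\alpha+3/2}hf=\mathcal Dv$, where
\[
\mathcal D\coloneqq-\partial_t^2+2(\alpha-1)\partial_t+\tfrac14-(\alpha-1)^2-\Delta_{\Sph^2}-2e^t .
\]
With the norms of $v$ taken on the cylinder, $\|\mathcal Dv\|=2\|r^\alpha F\|$ and $\|e^{t/2}v\|=\|r^{\alpha-3/2}f\|$. Integrating by parts,
\[
\Re\langle\partial_tv,\mathcal Dv\rangle=2(\alpha-1)\|\partial_tv\|^2+\|e^{t/2}v\|^2 .
\]
For $\alpha>1$, this gives $\|e^{t/2}v\|^2\le\|\mathcal Dv\|^2/(8\alpha-8)$, as required. For $\alpha=1$, we apply the Cauchy--Schwarz inequality instead to
\[
\Re\langle\partial_tv+\tfrac14v,\mathcal Dv\rangle\ge\tfrac14\|\partial_tv\|^2+\tfrac1{16}\|v\|^2+\tfrac12\|e^{t/2}v\|^2 .
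\]

Now let $F\in L^2_\alpha$ with $P^*F=0$. We show that $F$ is a limit in $L^2_\alpha$ of functions $hf$ as above. Suppose that $u\in L^2_{-\alpha}$ annihilates all of them. Then so does each term in the expansion of $u$ in spherical harmonics, and each term solves the radial equation at zero energy. For degree $\ell\ge1$, the irregular solution is not locally square integrable. For $\ell=0$, it is excluded by testing against an $f$ with $f(0)\ne0$. By \S\ref{sec:h}, each term therefore lies in the range of $P$, and $\langle u,F\rangle=0$. The Hahn--Banach theorem gives the approximation. The estimate passes to the limit by the continuity of $G_*$ and Fatou's lemma.
\end{proof}

For the last proof we use uniqueness in Calder\'on's problem, due to Sylvester and Uhlmann \cite{SU87}, in its version for unbounded potentials \cite{DKS13}. Let $B\subset\R^3$ be a ball, let $q_1,q_2\in L^{3/2}(B)$, and suppose that $0$ is not a Dirichlet eigenvalue of either operator $-\Delta+q_k$. If the two Dirichlet-to-Neumann maps agree, then $q_1=q_2$.

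\begin{proof}[Proof of Corollary \ref{cor:rigid}]
We first check that $\Pi=0$ in Step 2. If $\psi=-G_+V\psi$, then $P^*V\psi=0$, and Lemma \ref{lem:div} shows that $\|r^{\alpha-3/2}\psi\|$ is finite and satisfies
\[
\|r^{\alpha-3/2}\psi\|\le(2\alpha-2)^{-1/2}\|r^{3/2}V\|_{L^\infty}\|r^{\alpha-3/2}\psi\|.
\]
Taking $\alpha$ large gives $\psi=0$. Thus \eqref{eq:U} holds with $\bV=V$.

By Theorem \ref{th:one}, the hypothesis forces $\delta_j=0$ for all $j$, so $U=1$. Let $\varphi$ be a spherical harmonic and put $\psi\coloneqq(1+G_+V)^{-1}P\varphi$. Then $(h+V)\psi=0$, and $P^*V\psi=0$ by \eqref{eq:U}. Hence $\psi-P\varphi=-G_*V\psi$. If $V$ is supported in $\{r\le r_0\}$, Lemma \ref{lem:div} gives
\[
\|r^{\alpha-3/2}(\psi-P\varphi)\|\le r_0^\alpha\|V\psi\|\qquad\text{for }\alpha\ge2 .
\]
Letting $\alpha\to\infty$ shows that $\psi=P\varphi$ on $\{r>r_0\}$.

Dirichlet eigenvalues on concentric balls decrease strictly with the radius. We can therefore choose $B=\{r<r_1\}$, with $r_1>r_0$, on which $0$ is a Dirichlet eigenvalue of neither $h$ nor $h+V$. Then $P\varphi|_{\partial B}$ is a nonzero multiple of $\varphi$. As $\psi$ and $P\varphi$ have the same Cauchy data, the Dirichlet-to-Neumann maps of $q_1=-2/r$ and $q_2=-2/r+2V$ agree on every spherical harmonic. They are thus equal, and $V=0$.
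\end{proof}

\end{document}
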